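\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dive}{div}

\newtheorem{theo}{Theorem}
\newtheorem{defi}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Type I singularities of the Navier-Stokes equations]{Finite codimension of Type I singularities and blow up from horizontal data for the Navier-Stokes equations in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A solution of the three dimensional Navier-Stokes equations has a Type~I singularity if its $L^p$ norm, for some $3<p<\infty$, blows up at the rate of Leray's lower bound. Suppose that one such solution exists, possibly of infinite energy or driven by a bounded force. We prove that the initial data producing a Type~I singularity without any force then contain a Lipschitz graph of finite codimension. No self-similarity and no spectral information is assumed. We next show that this graph is reached from smooth, compactly supported data whose third component vanishes identically and whose norm in $\dot B^{-1}_{\infty,\infty}$ is arbitrarily small. Hence neither of these two conditions rules out Type~I singularities, unless there are none at all. The existence of a Type~I singularity has recently been announced; it is not proved here.
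\end{abstract}

\maketitle

\section{Introduction}

\subsection{On the blow up problem for the Navier-Stokes system}
This article deals with the Cauchy problem
\[
(NS)\qquad
\left\{
\begin{array}{c}
\partial_t u-\Delta u+u\cdot\nabla u+\nabla \pi=f\\
\dive u=0\\
u_{|t=0}=u_0
\end{array}
\right.
\]
for the velocity $u=(u^1,u^2,u^3)$ and the pressure $\pi$ of a viscous fluid filling $\R^3$. The force $f$ is zero unless it is explicitly mentioned. The system is then unchanged by the dilations $u\mapsto\lambda u(\lambda^2t,\lambda x)$.

J. Leray \cite{leray} observed that a solution which ceases to be regular at a time $T^*$ satisfies, for $3<p<\infty$,
\begin{equation}\label{leray}
\|u(t)\|_{L^p}\geq \frac{c}{(T^*-t)^{\kappa}}\quad\hbox{with}\quad \kappa=\frac12-\frac3{2p}
\end{equation}
(see also \cite{giga}). This rate is the one dictated by the scaling, and the singularities which follow it are said to be of Type~I. They cannot be exactly self-similar \cite{nrs,tsai}, and they are excluded in the axisymmetric case \cite{knss}. D. Albritton and T. Barker \cite{albrittonbarker} proved that the existence of local singularities with bounded scaled energy is equivalent to the failure of a Liouville theorem for ancient solutions.

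In 2026 a singular solution with a smooth force was constructed by OpenAI \cite{openai}, and the proof was simplified by Z. Lei and X. Ren \cite{leiren}. Constructions of that kind give rates faster than (\ref{leray}), see \cite{gevrey}. Since then L. Alp\"oge and T. Buckmaster \cite{ab} have announced a Type~I singularity without force, based on a backward discretely self-similar profile.

A single singular solution says little about which data can blow up, and two classical questions in that direction remain.

The first one concerns anisotropy. The system is globally well posed in two dimensions, and several large data theorems rely on the flow being nearly horizontal and having some additional structure (see for instance \cite{cg,liuzhang}). Moreover a critical bound on the single component $u^3$ is enough to continue a solution \cite{cheminzhang}. \emph{Is the solution global whenever $u_0$ is smooth, localized, and satisfies $u_0^3=0$?}

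The second one concerns smallness. Data which are small in $\dot H^{1/2}$ \cite{fujitakato}, or only in $BMO^{-1}$ \cite{kochtataru}, generate global solutions. \emph{Is the same true of smooth data which are small in the largest critical space $\dot B^{-1}_{\infty,\infty}$?} J. Bourgain and N. Pavlovi\'c \cite{bp} showed that the solution may become large at once (see also \cite{germain,yoneda}). The transfer from high to low frequencies which causes this was later used to obtain arbitrary growth \cite{palasek}, and non-uniqueness for rough data \cite{cp,cly}. None of these results produces a singularity from smooth data.

The obstacle is the same for both questions. One may try to steer a solution close to a singular one. But a limit of data with global solutions may well blow up, and the set of singular data could \emph{a priori} be so thin that every approximation misses it. For the same reason it is not clear whether a force, or a tail of infinite energy, can be removed from a singular solution. We refer to T. Tao \cite{taoloc} for the known implications between the various forms of the regularity problem.

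We remove this obstacle for Type~I singularities. Our first theorem says that if they exist at all, then some of them have only finitely many unstable directions. It is obtained by applying the multiplicative ergodic theorem to the action of the dilations on blow up limits. Our second theorem says that horizontal data which are small in $\dot B^{-1}_{\infty,\infty}$ are carried by the flow close to any given finite dimensional family of vector fields. A topological argument then turns this approximation into an exact singularity.

Let us say plainly where this stops. The final result is an equivalence: the answer to both questions is negative provided one Type~I singularity exists, in the sense of Definition~\ref{deftype} below. We do not prove that existence, so we fall short of an unconditional answer. We know the announcement \cite{ab} only through the account given in \cite{gevrey}, and no proof below depends on it. Singularities with a faster rate are not covered.

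\subsection{Definitions}
An exponent $p\in\,]3,\infty[$ is fixed throughout, and $\kappa$ is given by (\ref{leray}). We denote by $X$ the space of divergence free vector fields in $L^p(\R^3)$, and by $\|\cdot\|$ both its norm and the norm of operators on $X$. We write $S(t)=e^{t\Delta}$ for the heat flow and $\PP$ for the Leray projector, and we set
\[
\cQ(a,b)(t)=-\frac12\int_0^tS(t-t')\,\PP\dive(a\otimes b+b\otimes a)(t')\,dt'.
\]
The operator $S(t)\PP\dive$ is the convolution with a kernel $k_t$ such that $|k_t(x)|\leq C(\sqrt t+|x|)^{-4}$ (see \cite{kochtataru}). By Young's inequality,
\begin{align}
\|k_t\star(a\otimes b)\|_{L^p}&\leq Ct^{\kappa-1}\|a\|_{L^p}\|b\|_{L^p},\label{bil1}\\
\|k_t\star(a\otimes b)\|_{L^r}&\leq Ct^{-\frac12}\|a\|_{L^\infty}\|b\|_{L^r}\qquad(1\leq r\leq\infty).\label{bil2}
\end{align}

A force is called \emph{admissible} if it belongs to $L^\infty(\R^+;X)\cap L^\infty(\R^+\times\R^3)$. Any smooth, compactly supported force is admissible once its gradient part has been put into the pressure. By a solution of $(NS)$ we mean a continuous function with values in $X$ such that
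\[
u(t)=S(t)u_0+\cQ(u,u)(t)+\int_0^tS(t-t')f(t')\,dt'.
\]
By (\ref{bil1}), each $u_0$ in $X$ generates a unique maximal solution, and the norm of that solution tends to infinity at the life span $T^*$ if $T^*$ is finite (see \cite{giga}). When $f=0$, the life span is denoted by $T^*(u_0)$ and the solution by $\Phi_t(u_0)$.

\begin{defi}\label{deftype}
A solution has a Type~I singularity if $T^*$ is finite and
\[
\sup_{0\leq t<T^*}(T^*-t)^\kappa\|u(t)\|<\infty.
\]
\end{defi}

This covers the singular solutions bounded by $C(|x|+\sqrt{T^*-t})^{-1}$. It also covers every nonzero backward discretely self-similar solution, with or without rotation, which is continuous with values in $X$.

\begin{defi}
We denote by $\cH$ the space of smooth, compactly supported, divergence free vector fields whose third component is identically zero. For $q$ in $[1,\infty]$ we set
\[
\|a\|_{\dot B^{-1}_{\infty,q}}=\Bigl\|t^{\frac12}\|S(t)a\|_{L^\infty}\Bigr\|_{L^q(\R^+;\frac{dt}t)}.
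\]
\end{defi}

\subsection{Statement of the results}

\subsubsection{A stability result}
We begin with the structure of the set of singular data.

\begin{theo}\label{thcodim}
Suppose that $(NS)$ has a solution with a Type~I singularity, for some data in $X$ and some admissible force. Then there are
\begin{itemize}
\item a vector field $v_*$ in $X$,
\item a decomposition $X=E\oplus F$, with $E$ closed and $F$ finite dimensional,
\item a radius $r>0$ and a Lipschitz map $g$ from $\{b\in E:\|b\|\leq r\}$ into $F$, with $g(0)=0$,
\end{itemize}
such that, for every $b$ in that ball, the unforced solution with data $v_*+b+g(b)$ has a Type~I singularity at time~$1$.
\end{theo}

\noindent{\bf Remarks}
\begin{itemize}
\item The vector field $v_*$ comes from a blow up limit of the given solution. We do not claim that the given solution is itself stable.
\item Near a discretely self-similar solution, such a graph is a strong stable manifold of a fixed point. The point of the theorem is that the bound on the rate is enough. Periodicity is replaced by an invariant measure, as in the nonuniform stable manifold theory of D.~Ruelle \cite{ruelle}, R. Ma\~n\'e \cite{mane}, and Z. Lian and K. Lu \cite{lianlu}.
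\end{itemize}

\subsubsection{Horizontal data}
The next statement does not assume that singularities exist. We denote by $\Sigma_d$ the set of $\alpha=(\alpha_0,\dots,\alpha_d)$ in $[0,1]^{d+1}$ with $\sum\alpha_i=1$.

\begin{theo}\label{threach}
Let $v_0,\dots,v_d$ be in $X$, let $q$ be in $]2,\infty]$ and let $\eta>0$. There are $\tau\in\,]0,1]$ and $\varphi_0,\dots,\varphi_d$ in $\cH$ such that, for every $\alpha$ in $\Sigma_d$, the vector field $u_{0,\alpha}=\sum_i\sqrt{\alpha_i}\,\varphi_i$ satisfies
\[
\|u_{0,\alpha}\|_{\dot B^{-1}_{\infty,q}}\leq\eta,\qquad T^*(u_{0,\alpha})>\tau\qquad\hbox{and}\qquad
\Bigl\|\Phi_\tau(u_{0,\alpha})-\sum_{i=0}^d\alpha_iv_i\Bigr\|\leq\eta.
\]
\end{theo}

The $\varphi_i$ are sums of horizontal vector fields oscillating in the vertical variable. For such data the nonlinear term does not differentiate the oscillation. We take this cancellation, and the exponential weight which absorbs the large linear terms, from J.-Y. Chemin and I.~Gallagher \cite{cg}, who used them to construct global solutions. Spreading the data over many frequencies to make it small goes back to \cite{bp,germain,yoneda}, and prescribing the low frequency output is done in \cite{cp,palasek,cly}. The convexity argument is akin to the one used in control theory by A. Agrachev and A.~Sarychev \cite{as}.

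Together, the two theorems give our main result.

\begin{theo}\label{thmain}
The following two assertions are equivalent.
\begin{itemize}
\item[(i)] For some data in $X$ and some admissible force, the solution of $(NS)$ has a Type~I singularity.
\item[(ii)] For every $a$ in $X$, every open ball $\Omega$, every $q\in\,]2,\infty]$, every $s\in[0,\frac12[$ and every $\e>0$, there is $\varphi$ in $\cH$, supported in $\Omega$, such that
\[
\|\varphi\|_{\dot B^{-1}_{\infty,q}}+\|\varphi\|_{H^s}\leq\e
\]
and such that the unforced solution with data $a+\varphi$ has a Type~I singularity before time~$\e$.
\end{itemize}
\end{theo}

\noindent{\bf Remarks}
\begin{itemize}
\item Take $a=0$. The data is then smooth, compactly supported, horizontal and small in $\dot B^{-1}_{\infty,q}$, and the solution is the classical one, of finite energy. Its velocity is unbounded near $T^*$, since otherwise (\ref{bil2}) and Gronwall's lemma would keep it bounded in $X$. So (i) implies a negative answer to both questions above.
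\item The ranges of $q$ and $s$ are optimal. Small data in $\dot B^{-1}_{\infty,2}\subset BMO^{-1}$ or in $H^{1/2}$ generate global solutions, by \cite{kochtataru} and \cite{fujitakato}.
\item In particular, a bounded force or an infinite energy is never needed to produce a Type~I singularity.
\item If the profile announced in \cite{ab} belongs to $L^p$ for some $3<p<\infty$, for instance if it is bounded and decays like $|x|^{-1}$, then (i) holds for that $p$.
\end{itemize}

Theorems \ref{thcodim}, \ref{threach} and \ref{thmain} are proved in Sections \ref{sec1}, \ref{sec2} and \ref{sec3} respectively.

\section{Proof of Theorem \ref{thcodim}}\label{sec1}

\subsection{Main steps of the proof}
We need three lemmas. The first one describes the flow near a solution which is bounded in $X$.

\begin{lemma}\label{lemflow}
For every $M>0$ there are $C_1,r_1>0$ with the following property. Let $v\in X$ and $0<T\leq1$ be such that $T<T^*(v)$ and $\|\Phi_t(v)\|\leq M$ on $[0,T]$. If $\|h\|\leq r_1$, then $T^*(v+h)>T$ and, on $[0,T]$,
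\[
\Phi_t(v+h)=\Phi_t(v)+Z_th+n_t(h).
\]
Here $Z_t$ is linear, $\|Z_t\|\leq C_1$, $n_t(0)=0$ and
\[
\|n_t(h)-n_t(h')\|\leq C_1(\|h\|+\|h'\|)\|h-h'\|\quad\hbox{for}\quad\|h\|,\|h'\|\leq r_1.
\]
Moreover $Z_T-S(T)$ is compact on $X$, and $Z_T$ depends continuously on $v$ in the operator norm.
\end{lemma}

The second lemma provides a compact set of singular solutions on which the dilations act. An \emph{ancient solution} is a continuous map $U$ from $]-\infty,0[$ into $X$ which solves the unforced system starting from every negative time. Given positive numbers $M$, $\rho$ and $c_0$, let $\cK$ be the set of ancient solutions such that
\begin{align}
&\|U(t)\|\leq M|t|^{-\kappa}&&\hbox{for all }t<0,\label{K1}\\
&\max_{|x|\leq\rho2^{-n}}2^{-n}|U(-4^{-n},x)|\geq c_0&&\hbox{for all }n\in\Z.\label{K2}
\end{align}
We endow $\cK$ with the metrizable topology of uniform convergence on compact subsets of $]-\infty,0[\,\times\R^3$. Both conditions are preserved by
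\[
(\sigma U)(t,x)=\frac12U\Bigl(\frac t4,\frac x2\Bigr)
\]
and by its inverse, so $\sigma$ is a homeomorphism of $\cK$.

\begin{lemma}\label{lemK}
Under the assumption of Theorem \ref{thcodim}, the numbers $M$, $\rho$ and $c_0$ can be chosen so that $\cK$ is compact and not empty. Every $U$ in $\cK$ satisfies $T^*(U(-1))=1$.
\end{lemma}

For $v$ in $X$ with $T^*(v)>3/4$, let us define
\[
(\cR v)(x)=\frac12\Phi_{\frac34}(v)\Bigl(\frac x2\Bigr),\qquad\hbox{so that}\qquad \cR(U(-1))=(\sigma U)(-1).
\]
The dilation $v\mapsto\frac12v(\cdot/2)$ multiplies the norm of $X$ by $4^{-\kappa}$. By (\ref{K1}), the elements of $\cK$ are uniformly bounded in $X$ on $[-1,-1/4]$. So Lemma \ref{lemflow} gives constants $C_1\geq1$ and $r_1>0$ such that, for all $U$ in $\cK$ and $\|h\|,\|h'\|\leq r_1$,
\begin{equation}\label{expand}
\begin{gathered}
\cR(U(-1)+h)=(\sigma U)(-1)+A(U)h+\cN(U,h),\qquad \|A(U)\|\leq C_1,\\
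\cN(U,0)=0,\qquad\|\cN(U,h)-\cN(U,h')\|\leq C_1(\|h\|+\|h'\|)\|h-h'\|.
\end{gathered}
\end{equation}
Furthermore, with $(A_*h)(x)=\frac12(S(\frac34)h)(\frac x2)$,
\begin{equation}\label{quasi}
A(U)-A_*\ \hbox{ is compact}\qquad\hbox{and}\qquad\|A_*\|\leq4^{-\kappa}<1.
\end{equation}
The third lemma is a dichotomy for this linear part along a well chosen orbit.

\begin{lemma}\label{lemdich}
There are $U$ in $\cK$, constants $\gamma,D>0$ and bounded projections $(P_n)_{n\geq0}$ of $X$, with finite dimensional ranges $F_n$, such that the following holds. Set
\[
A_n=A(\sigma^nU),\qquad A_{m,n}=A_{m-1}\cdots A_n,\qquad A_{n,n}={\rm Id},\qquad Q_n={\rm Id}-P_n.
\]
Then $A_n$ is a bijection from $F_n$ onto $F_{n+1}$ and, for $m\geq n\geq0$,
\begin{align}
\|A_{m,n}Q_n\|&\leq De^{\gamma n/2}e^{-3\gamma(m-n)},\label{stable}\\
\|(A_{m,n}|_{F_n})^{-1}P_m\|&\leq De^{\gamma m/2}e^{\gamma(m-n)/2}.\label{unstable}
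\end{align}
\end{lemma}

\noindent{\bf End of the proof of Theorem \ref{thcodim}.}
Let $U$ be given by Lemma \ref{lemdich}. We set $v_n=(\sigma^nU)(-1)$ and $\cN_n=\cN(\sigma^nU,\cdot)$, and we choose $v_*=v_0$, $F=F_0$ and $E=\ker P_0$. We look for sequences $w=(w_n)_{n\geq0}$ in $X$ such that
\begin{equation}\label{recur}
w_{n+1}=A_nw_n+\cN_n(w_n)\qquad\hbox{and}\qquad\|w\|_\gamma=\sup_{n\geq0}e^{\gamma n}\|w_n\|\leq r_1.
\end{equation}
For $b$ in $E$, let us define
\[
(\cT_bw)_n=A_{n,0}b+\sum_{k=0}^{n-1}A_{n,k+1}Q_{k+1}\cN_k(w_k)-\sum_{k=n}^\infty(A_{k+1,n}|_{F_n})^{-1}P_{k+1}\cN_k(w_k).
\]
By (\ref{expand}) we have
\[
\|\cN_k(w_k)-\cN_k(w'_k)\|\leq C_1e^{-2\gamma k}(\|w\|_\gamma+\|w'\|_\gamma)\|w-w'\|_\gamma.
\]
On the other hand
\[
\sum_{k=0}^{n-1}e^{\frac\gamma2(k+1)-3\gamma(n-k-1)-2\gamma k}+\sum_{k=n}^\infty e^{\frac\gamma2(k+1)+\frac\gamma2(k+1-n)-2\gamma k}\leq C_\gamma e^{-\frac32\gamma n}.
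\]
So (\ref{stable}) and (\ref{unstable}) give, for some constant $C_2$,
\[
\|\cT_b0\|_\gamma\leq D\|b\|\qquad\hbox{and}\qquad
\|\cT_bw-\cT_bw'\|_\gamma\leq C_2(\|w\|_\gamma+\|w'\|_\gamma)\|w-w'\|_\gamma.
\]
Let us fix $r>0$ such that $2Dr\leq r_1$ and $8C_2Dr\leq1$. If $\|b\|\leq r$, then $\cT_b$ is a contraction of ratio $1/2$ of the ball $\|w\|_\gamma\leq2Dr$. Its fixed point $w(b)$ is a Lipschitz function of $b$ and vanishes for $b=0$. It solves (\ref{recur}), because
\[
(\cT_bw)_{n+1}-A_n(\cT_bw)_n=(Q_{n+1}+P_{n+1})\cN_n(w_n).
\]
Its first term is $w_0=b+g(b)$ with $g(b)$ in $F$, and this defines $g$.

By (\ref{expand}) and (\ref{recur}) we have $\cR(v_n+w_n)=v_{n+1}+w_{n+1}$ for all $n$. Hence the solution $u$ with data $v_*+b+g(b)$ exists on $[0,1[$ and is given by
\[
u(t,x)=2^n\,\Phi_{1-4^n(1-t)}(v_n+w_n)(2^nx)\qquad\hbox{for}\quad4^{-n-1}\leq1-t\leq4^{-n}.
\]
On that time interval Lemma \ref{lemflow} yields $\|u(t)\|\leq C4^{n\kappa}\leq C(1-t)^{-\kappa}$. Finally $T^*(v_n)=1$, so $\|v_n\|\geq c$ by (\ref{leray}). It follows that
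\[
\|u(1-4^{-n})\|\geq4^{n\kappa}(c-r_1e^{-\gamma n}),
\]
which tends to infinity. Thus $u$ has a Type~I singularity at time $1$. \hfill$\square$

\subsection{Proof of Lemma \ref{lemflow}}
Let $u(t)=\Phi_t(v)$ and $Y=C([0,T];X)$. By (\ref{bil1}), $\cQ$ is a bounded bilinear map on $Y$. The operator $L=2\cQ(u,\cdot)$ has norm at most $CM\lambda^{-\kappa}$ when $Y$ is given the norm $\sup_te^{-\lambda t}\|w(t)\|$. Taking $\lambda$ large, we see that ${\rm Id}-L$ is invertible on $Y$, and that its inverse is bounded in terms of $M$ only.

Now $u+w$ is the solution with data $v+h$ if and only if
\[
w=Zh+({\rm Id}-L)^{-1}\cQ(w,w),\qquad\hbox{where}\qquad Zh=({\rm Id}-L)^{-1}S(\cdot)h.
\]
For $\|h\|$ small in terms of $M$, the contraction principle gives a solution $w$, which is a Lipschitz function of $h$ and vanishes at $h=0$. The bounds on $Z_t$ and $n_t$ follow. In particular $u$ depends continuously on $v$, and therefore so do $L$ and $Z$.

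It remains to prove compactness. For $a$ in $L^p$ and $t>0$, the operator $b\mapsto k_t\star(a\otimes b+b\otimes a)$ has norm at most $C\|k_t\|_{L^{p'}}\|a\|_{L^p}$ on $L^p$. Approximating $k_t$ and $a$ by continuous, compactly supported functions, we find that this operator is compact. Let $(h_j)$ tend weakly to zero in $X$. For each $t$, the sequence $(Z_th_j)$ tends weakly to zero. So the integrand in
\[
(Z_T-S(T))h_j=2\cQ(u,Zh_j)(T)
\]
tends to zero in $X$ at each time $t<T$, and it is bounded by $C(T-t)^{\kappa-1}$. By dominated convergence the integral tends to zero in $X$. Since $X$ is reflexive, $Z_T-S(T)$ is compact. \hfill$\square$

\subsection{Proof of Lemma \ref{lemK}}
We first record a compactness property.

\begin{prop}\label{propcomp}
Let $u_j$ be solutions on $[-T_j,0[$, with $T_j\to\infty$, which satisfy (\ref{K1}) there. Assume that their forces tend to zero in $L^\infty_t(L^p\cap L^\infty)$. Then a subsequence converges locally uniformly to an ancient solution satisfying (\ref{K1}).
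\end{prop}

\begin{proof}
If $p\leq m\leq m'\leq\infty$, Young's inequality gives
\[
\|k_t\star(u\otimes u)\|_{L^{m'}}\leq Ct^{-\frac12-\frac32(\frac2m-\frac1{m'})}\|u\|_{L^m}^2.
\]
This is integrable at $t=0$ as soon as $\frac1m-\frac1{m'}<\frac13-\frac1p$. After finitely many uses of the Duhamel formula, we conclude that $(u_j)$ is bounded in $L^\infty(I\times\R^3)$ for every compact interval $I$ of $]-\infty,0[$. The same formula then gives uniform H\"older bounds in space and time (see \cite{knss}), and Ascoli's theorem provides a locally uniform limit $U$.

The kernels are integrable, so we can pass to the limit in the Duhamel formula by dominated convergence. Fatou's lemma gives (\ref{K1}). The Duhamel formula and (\ref{bil1}) then show that $U$ is continuous with values in $X$.
\end{proof}

Since (\ref{K2}) is a closed condition, this proves that $\cK$ is compact. If $U$ belongs to $\cK$ and $T^*(U(-1))>1$, then the above $L^\infty$ bound holds up to time $0$, which contradicts (\ref{K2}). Hence $T^*(U(-1))=1$.

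Let us now choose the constants so that $\cK$ is not empty. By (\ref{bil2}) with $r=\infty$, Picard's iteration converges in $L^\infty$ for small data, and bounded solutions of the integral equation are unique. So there is $c_0>0$ such that every solution on $[-1,0[$ which is bounded on compact time intervals satisfies
\begin{equation}\label{smallinfty}
\|u(-1)\|_{L^\infty}\leq c_0\ \hbox{ and }\ \|f\|_{L^\infty}\leq\frac{c_0}4
\quad\Longrightarrow\quad\sup_{-1\leq t<0}\|u(t)\|_{L^\infty}\leq\frac32c_0.
\end{equation}

Let $u$ be the given singular solution. After a translation in time, it is defined on $[-T^*,0[$ and satisfies (\ref{K1}) for some $M$. For $n$ large and $y$ in $\R^3$, we set
\[
u^{n,y}(t,x)=2^{-n}u(4^{-n}t,y+2^{-n}x)\qquad\hbox{and}\qquad m_n(y)=2^{-n}|u(-4^{-n},y)|.
\]
The solutions $u^{n,y}$ satisfy (\ref{K1}). Their forces are $O(2^{-n(3-3/p)})$ in $L^\infty_t(L^p\cap L^\infty)$, so Proposition \ref{propcomp} applies to them.

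For all large $n$ we have
\begin{equation}\label{mlarge}
\sup_y m_n(y)>c_0.
\end{equation}
Otherwise (\ref{smallinfty}), applied to $u^{n,0}$, would show that $u$ is bounded up to time $0$. By (\ref{bil2}) and Gronwall's lemma it would then stay bounded in $X$.

Next we trace concentration backward in time, an idea used in quantitative form in \cite{taoquant,barkerprange}. We claim that there are $n_0$ and $\rho$ such that, for $n\geq n_0$,
\begin{equation}\label{back}
m_{n+1}(y)\geq c_0\quad\Longrightarrow\quad m_n(y')\geq c_0\ \hbox{ for some $y'$ with }\ |y'-y|\leq\rho2^{-n-1}.
\end{equation}
If not, there are $n_j\to\infty$ and points $y_j$ such that
\[
|u^{n_j,y_j}(-1/4,0)|\geq2c_0\qquad\hbox{and}\qquad|u^{n_j,y_j}(-1,x)|<c_0\quad\hbox{for}\quad|x|\leq j.
\]
A limit $U$ of these solutions satisfies $\|U(-1)\|_{L^\infty}\leq c_0$ and $|U(-1/4,0)|\geq2c_0$, in contradiction with (\ref{smallinfty}). This proves (\ref{back}).

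For $j$ large, (\ref{mlarge}) gives a point $y_j$ with $m_{2j}(y_j)\geq c_0$. Iterating (\ref{back}), we find for each $n$ in $[n_0,2j]$ a point at distance at most $\rho2^{-n}$ from $y_j$ at which $m_n\geq c_0$. In other words, $u^{j,y_j}$ satisfies the inequality in (\ref{K2}) for $n_0-j\leq n\leq j$. Any limit of this sequence belongs to $\cK$. \hfill$\square$

\subsection{Proof of Lemma \ref{lemdich}}
We use the multiplicative ergodic theorem for operators which need not be injective, due to C. Gonz\'alez-Tokman and A. Quas \cite{gtq1,gtq2}. The following form is enough for us.

\begin{prop}\label{propmet}
Let $\sigma$ be an invertible, ergodic, measure preserving map of a Lebesgue probability space $(\cK,\mu)$, and let $X$ be a separable, reflexive Banach space. Let $U\mapsto A(U)$ be a bounded, strongly measurable family of operators on $X$, each of which differs by a compact operator from a fixed operator $A_*$ with $\|A_*\|<1$. Set
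\[
A^{(n)}(U)=A(\sigma^{n-1}U)\cdots A(U).
\]
Then there are $\gamma>0$ and, on an invariant set of full measure, a measurable decomposition $X=E(U)\oplus F(U)$, with $E(U)$ closed and $F(U)$ finite dimensional, such that
\begin{itemize}
\item[(a)] $A(U)$ maps $E(U)$ into $E(\sigma U)$, and $F(U)$ bijectively onto $F(\sigma U)$;
\item[(b)] $\limsup_n\frac1n\log\|A^{(n)}(U)h\|\leq-4\gamma$ for every $h$ in $E(U)$;
\item[(c)] $\limsup_n\frac1n\log\|(A^{(n)}(U)|_{F(U)})^{-1}\|\leq0$.
\end{itemize}
\end{prop}

Indeed $A^{(n)}(U)-A_*^n$ is compact, so the index of compactness of the cocycle is at most $\log\|A_*\|<0$. According to \cite{gtq1,gtq2}, the Lyapunov exponents above that index are isolated and have finite multiplicity. One takes for $F(U)$ the sum of the Oseledets spaces with nonnegative exponents, and for $E(U)$ the next space in the Oseledets filtration. If there is no such exponent, then $F(U)=\{0\}$. Property (c) is the finite dimensional Oseledets theorem on $F$.

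In our situation $\sigma$ is a homeomorphism of a nonempty compact metric space, so it has an ergodic invariant Borel probability measure $\mu$. By (\ref{K1}), the map $U\mapsto U(-1)$ is continuous from $\cK$ into $X$ with its weak topology. As $X$ is separable, this map is Borel for the norm topology. By Lemma \ref{lemflow}, $A(U)$ is a continuous function of $U(-1)$, hence a measurable function of $U$. In view of (\ref{expand}) and (\ref{quasi}), Proposition \ref{propmet} applies. Note that no compactness in the norm of $X$ is required.

It remains to turn (b) and (c) into uniform estimates along one orbit. Let $D_1(U)$ and $D_2(U)$ be the smallest numbers in $[1,\infty]$ such that, for all $n\geq0$,
\[
\|A^{(n)}(U)|_{E(U)}\|\leq D_1(U)e^{-3\gamma n}\qquad\hbox{and}\qquad
\|(A^{(n)}(U)|_{F(U)})^{-1}\|\leq D_2(U)e^{\gamma n/2}.
\]
These are measurable functions. They are finite almost everywhere, the first by (b) and the Banach-Steinhaus theorem, the second by (c). From $A^{(n+1)}(U)=A^{(n)}(\sigma U)A(U)$ and (a) we get
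\[
D_1(U)\leq C_1e^{3\gamma}D_1(\sigma U)\qquad\hbox{and}\qquad D_2(\sigma U)\leq C_1e^{\gamma/2}D_2(U).
\]
So each of the functions $\log D_i\circ\sigma-\log D_i$ is bounded on one side. By Birkhoff's theorem its averages, which equal $\frac1n(\log D_i\circ\sigma^n-\log D_i)$, converge almost everywhere in $[-\infty,\infty]$. They tend to zero in measure, because $\sigma$ preserves $\mu$. Hence
\begin{equation}\label{tempered}
\lim_{n\to\infty}\frac1n\log D_i(\sigma^nU)=0\qquad\hbox{for almost every }U\hbox{ and for }i=1,2.
\end{equation}

Let $P(U)$ be the projection onto $F(U)$ along $E(U)$. For $h$ in $X$ and $a=P(U)h$, we have
\[
C_1^n\|h\|\geq\|A^{(n)}(U)h\|\geq D_2^{-1}e^{-\gamma n/2}\|a\|-D_1e^{-3\gamma n}(\|a\|+\|h\|).
\]
We choose the smallest $n$ such that $e^{2\gamma n}\geq2D_1D_2$. This gives
\[
\|a\|\leq(1+2D_2e^{\gamma n/2}C_1^n)\|h\|.
\]
So there is a constant $C_3$, depending only on $C_1$ and $\gamma$, such that $\widetilde D=C_3(D_1D_2)^{C_3}$ is an upper bound for $D_1$, $D_2$, $\|P\|$ and $\|{\rm Id}-P\|$.

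By (\ref{tempered}) we can find $U$ and $D$ such that $\widetilde D(\sigma^nU)\leq D^{1/2}e^{\gamma n/4}$ for all $n\geq0$. With $P_n=P(\sigma^nU)$, the estimates (\ref{stable}) and (\ref{unstable}) follow. \hfill$\square$

\section{Proof of Theorem \ref{threach}}\label{sec2}

We first determine which vector fields can be produced by the self-interaction of horizontal ones.

\begin{lemma}\label{lemcone}
The finite sums $-\sum_j\PP(B_j\cdot\nabla B_j)$, with $B_j$ in $\cH$, are dense in $X$.
\end{lemma}

\begin{proof}
These sums form a convex cone. If it is not dense, the Hahn-Banach theorem gives a nonzero, divergence free vector field $\psi$ in $L^{p'}$ such that
\[
-\int_{\R^3}(B\cdot\nabla B)\cdot\psi\,dx\geq0\qquad\hbox{for all }B\in\cH.
\]
As $\cH$ is invariant under translations, we may convolve $\psi$ with a nonnegative mollifier and assume that it is smooth. Then $\int(B\otimes B):\nabla\psi\,dx\geq0$.

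Let $b$ be a real test function. We take $B=(\partial_2\phi,-\partial_1\phi,0)$ with $\phi=K^{-1}b(x)\sin(Kx_2)$, and let $K$ tend to infinity. We obtain $\int b^2\partial_1\psi^1\,dx\geq0$. Thus $\psi^1$ is nondecreasing in $x_1$, and since it belongs to $L^{p'}$ it vanishes. Exchanging $x_1$ and $x_2$ gives $\psi^2=0$. The divergence condition now reads $\partial_3\psi^3=0$, so $\psi^3=0$ as well. This is a contradiction.
\end{proof}

Let $B_1,\dots,B_J$ be in $\cH$. For $\theta$ in $[0,1]^J$ and $N\geq1$, we set $N_j=2^jN$ and
\[
a_{N,\theta}=2\sum_{j=1}^J\sqrt{\theta_j}\,N_j\cos(N_jx_3)B_j,\qquad
V_\theta=-\sum_{j=1}^J\theta_j\,\PP(B_j\cdot\nabla B_j).
\]
Since $B_j^3=0$, the vector field $a_{N,\theta}$ belongs to $\cH$. We write $B_j(x)=\int e^{ix\cdot\xi}\widehat B_j(\xi)\,d\xi$ and $\beta_j=\|\widehat B_j\|_{L^1}$.

\begin{lemma}\label{lembesov}
There is a universal constant $C$ such that, for $q$ in $[1,\infty]$,
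\[
\limsup_{N\to\infty}\ \sup_\theta\|a_{N,\theta}\|_{\dot B^{-1}_{\infty,q}}\leq C\|(\beta_j)\|_{\ell^q}.
\]
\end{lemma}

\begin{proof}
We split the frequencies at $|\xi|=N_j/2$ and use the rapid decay of $\widehat B_j$. With a constant $C_B$ depending on the $B_j$, this gives
\[
\|S(t)(e^{\pm iN_jx_3}B_j)\|_{L^\infty}\leq\int e^{-t|\xi\pm N_je_3|^2}|\widehat B_j(\xi)|\,d\xi
\leq\beta_je^{-tN_j^2/4}+C_BN_j^{-2}\min(1,t^{-\frac32}).
\]
With $\chi(t)=t^{1/2}e^{-t/4}$, it follows that
\[
t^{\frac12}\|S(t)a_{N,\theta}\|_{L^\infty}\leq2\sum_j\beta_j\chi(N_j^2t)+\frac{2C_B}N\min(t^{\frac12},t^{-1}).
\]
The last term tends to zero in $L^q(dt/t)$. The function $\chi$ belongs to $L^1(dt/t)$, and $\sum_{j\in\Z}\chi(4^jt)$ is bounded. So the sum is at most $C\|(\beta_j)\|_{\ell^q}$ in $L^q(dt/t)$ for $q=1$ and $q=\infty$, and for all $q$ by interpolation.
\end{proof}

The next lemma describes what remains of the solution once the oscillations have been dissipated.

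\begin{lemma}\label{lemlayer}
Let $\tau_N=1/N$. For $N$ large we have $T^*(a_{N,\theta})>\tau_N$ for all $\theta$, and
\[
\lim_{N\to\infty}\ \sup_\theta\|\Phi_{\tau_N}(a_{N,\theta})-V_\theta\|=0.
\]
\end{lemma}

\begin{proof}
In this proof the constants depend on the $B_j$, but not on $N$ or $\theta$. We look for the solution in the form $W+R$, with
\[
W(t)=2\sum_j\sqrt{\theta_j}\,N_je^{-N_j^2t}\cos(N_jx_3)B_j,\qquad\|W(t)\|_{L^\infty}\leq CNe^{-N^2t}.
\]
The equation for $R$ is
\begin{equation}\label{eqR}
R=R_0+2\cQ(W,R)+\cQ(R,R),\qquad R_0(t)=\int_0^tS(t-t')G(t')\,dt',
\end{equation}
where $G=(\Delta-\partial_t)W-\PP(W\cdot\nabla W)$. We have
\[
(\Delta-\partial_t)W=2\sum_j\sqrt{\theta_j}\,N_je^{-N_j^2t}\bigl(\cos(N_jx_3)\Delta B_j-2N_j\sin(N_jx_3)\partial_3B_j\bigr).
\]
As $W^3=0$, the operator $W\cdot\nabla$ does not act on the cosines, so
\[
W\cdot\nabla W=4\sum_{j,k}\sqrt{\theta_j\theta_k}\,N_jN_ke^{-(N_j^2+N_k^2)t}\cos(N_jx_3)\cos(N_kx_3)\,B_j\cdot\nabla B_k.
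\]
The $N_j$ are distinct. Hence $G=G_1+G_2$, where
\[
G_1(t)=-\sum_j2N_j^2e^{-2N_j^2t}\,\theta_j\,\PP(B_j\cdot\nabla B_j)
\]
and $G_2$ is the sum of a fixed number of terms $c(t)\PP(e^{imNx_3}b)$. In each of these terms $m$ is a nonzero integer, $b$ is a fixed test vector field, and $|c(t)|\leq CN^2e^{-N^2t}$. In particular $\|R_0(t)\|\leq C$ for all $t$.

\medskip
\noindent\emph{Bound on $R$.} Let $\omega(t)=1-e^{-N^2t}$, which takes its values in $[0,1]$. We equip $C([0,\tau_N];X)$ with the norm
\[
\|R\|_\lambda=\sup_te^{-\lambda\omega(t)}\|R(t)\|.
\]
Splitting the integral at $t-t'=\lambda^{-1}N^{-2}$, we find
\[
\int_0^t\frac{Ne^{-N^2t'}}{\sqrt{t-t'}}\,e^{-\lambda(\omega(t)-\omega(t'))}dt'
\leq\frac2{\sqrt\lambda}+\sqrt\lambda\int_0^t\omega'(t')e^{-\lambda(\omega(t)-\omega(t'))}dt'\leq\frac3{\sqrt\lambda}.
\]
By (\ref{bil2}) we can therefore fix $\lambda$, independently of $N$, so that $\|2\cQ(W,R)\|_\lambda\leq\frac14\|R\|_\lambda$. By (\ref{bil1}),
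\[
\|\cQ(R,R')\|_\lambda\leq Ce^{\lambda}\tau_N^\kappa\|R\|_\lambda\|R'\|_\lambda.
\]
So for $N$ large the right-hand side of (\ref{eqR}) is a contraction of a ball whose radius does not depend on $N$ or $\theta$. This shows that $T^*(a_{N,\theta})>\tau_N$ and that $\|R(t)\|\leq C$ on $[0,\tau_N]$.

\medskip
\noindent\emph{Value at time $\tau_N$.} Clearly $\|W(\tau_N)\|\leq CNe^{-N}$ and $\|\cQ(R,R)(\tau_N)\|\leq CN^{-\kappa}$. Splitting the integral at $\tau_N/2$, we also get
\[
\|\cQ(W,R)(\tau_N)\|\leq C\int_0^{\tau_N}\frac{Ne^{-N^2t}}{\sqrt{\tau_N-t}}\,dt\leq C\bigl(N^{-\frac12}+N^{\frac12}e^{-N/2}\bigr).
\]
The identity
\[
imN\,e^{imNx_3}b=\partial_3(e^{imNx_3}b)-e^{imNx_3}\partial_3b
\]
shows that $\|S(t)(e^{imNx_3}b)\|_{L^p}\leq CN^{-1/2}$ for $t\geq\tau_N/2$. So the contribution of $G_2$ to $R_0(\tau_N)$ is $O(N^{-1/2}+e^{-N/2})$ in $X$.

Finally the integral of $2N_j^2e^{-2N_j^2t}$ over $[0,\tau_N]$ tends to $1$, and the heat flow is strongly continuous on $X$. So the contribution of $G_1$ tends to $V_\theta$, uniformly in $\theta$. The lemma is proved.
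\end{proof}

We can now prove Theorem \ref{threach}. By Lemma \ref{lemcone} there are $B_1,\dots,B_J$ in $\cH$ and a partition of $\{1,\dots,J\}$ into sets $I_0,\dots,I_d$ such that
\begin{equation}\label{vertices}
\Bigl\|v_i+\sum_{j\in I_i}\PP(B_j\cdot\nabla B_j)\Bigr\|\leq\frac\eta2\qquad\hbox{for}\quad0\leq i\leq d.
\end{equation}
Replacing each $B_j$ by $m$ copies of $m^{-1/2}B_j$ leaves (\ref{vertices}) unchanged, and multiplies $\|(\beta_j)\|_{\ell^q}$ by $m^{\frac1q-\frac12}$. As $q>2$, we may thus assume that the right-hand side in Lemma \ref{lembesov} is at most $\eta/2$. Let us set
\[
\varphi_i=2\sum_{j\in I_i}N_j\cos(N_jx_3)B_j.
\]
Then $u_{0,\alpha}=a_{N,\theta}$, where $\theta_j=\alpha_i$ for $j$ in $I_i$, and (\ref{vertices}) gives $\|V_\theta-\sum_i\alpha_iv_i\|\leq\eta/2$. The conclusion follows from Lemmas \ref{lembesov} and \ref{lemlayer}, with $N$ large and $\tau=\tau_N$. \hfill$\square$

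\section{Proof of Theorem \ref{thmain}}\label{sec3}

It is obvious that (ii) implies (i). For the converse, we adjust finitely many parameters by a topological argument, as is customary in the construction of singular solutions of parabolic equations (see \cite{bk,merlezaag}).

Assume (i), and let $v_*$, $E$, $F$, $r$ and $g$ be given by Theorem \ref{thcodim}. We denote by $P$ the projection onto $F$ along $E$, and we set $Q={\rm Id}-P$. Let $a$, $\Omega$, $q$, $s$ and $\e$ be as in (ii). Since $g$ is continuous and $g(0)=0$, we can fix $\eta\in\,]0,\e/2]$ such that, for $h$ in $X$,
\begin{equation}\label{choiceeta}
\|h\|\leq2\eta\quad\Longrightarrow\quad\|Qh\|\leq r\quad\hbox{and}\quad\|g(Qh)-Ph\|\leq1.
\end{equation}

Let $d$ be the dimension of $F$, and let $\mathcal B$ be its closed unit ball. We choose a simplex of $F$ containing $\mathcal B$, with vertices $z_0,\dots,z_d$, and we write $\alpha(z)\in\Sigma_d$ for the barycentric coordinates of a point $z$ of $\mathcal B$. Let us apply Theorem \ref{threach} to the vector fields $v_i=v_*+z_i$. We obtain a time $\tau\leq1$ and a continuous family $\psi_z=u_{0,\alpha(z)}$, contained in a finite dimensional subspace of $\cH$, such that
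\[
\|\psi_z\|_{\dot B^{-1}_{\infty,q}}\leq\eta\qquad\hbox{and}\qquad\|\Phi_\tau(\psi_z)-v_*-z\|\leq\eta\qquad\hbox{for all }z\in\mathcal B.
\]

We now add the vector field $a$, seen at a small scale. Let $x_0$ be the center of $\Omega$, and for $\delta\in\,]0,1]$ let $a_\delta(x)=\delta a(x_0+\delta x)$. Then $\|a_\delta\|=\delta^{2\kappa}\|a\|$, which tends to zero with $\delta$. The family $(\psi_z)$ is compact in $X$. So by Lemma \ref{lemflow}, for $\delta$ small enough, $T^*(a_\delta+\psi_z)>\tau$ for all $z$ in $\mathcal B$, and
\[
h(z)=\Phi_\tau(a_\delta+\psi_z)-v_*-z
\]
is a continuous function of $z$ with $\|h(z)\|\leq2\eta$.

By (\ref{choiceeta}), the continuous map $z\mapsto g(Qh(z))-Ph(z)$ sends $\mathcal B$ into itself. Brouwer's theorem gives a fixed point $z$, and for this point
\[
\Phi_\tau(a_\delta+\psi_z)=v_*+z+Ph(z)+Qh(z)=v_*+b+g(b),\qquad\hbox{with}\quad b=Qh(z).
\]
By Theorem \ref{thcodim}, the unforced solution with data $a_\delta+\psi_z$ has a Type~I singularity at time $1+\tau$.

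It remains to return to the original scale. The vector field
\[
\varphi(x)=\frac1\delta\,\psi_z\Bigl(\frac{x-x_0}\delta\Bigr)
\]
belongs to $\cH$, and the solution with data $a+\varphi$ has a Type~I singularity at time $\delta^2(1+\tau)\leq2\delta^2$. The norm of $\dot B^{-1}_{\infty,q}$ is invariant under this change of scale, so $\|\varphi\|_{\dot B^{-1}_{\infty,q}}\leq\e/2$.

The family $(\psi_z)$ does not depend on $\delta$. It is bounded in $H^s$ and supported in a fixed ball. Hence $\|\varphi\|_{H^s}\leq C\delta^{\frac12-s}$, and $\varphi$ is supported within distance $C\delta$ of $x_0$. Taking $\delta$ small enough gives (ii). \hfill$\square$

\begin{thebibliography}{99}

\bibitem{as} A. Agrachev and A. Sarychev, Navier-Stokes equations: controllability by means of low modes forcing, {\it J. Math. Fluid Mech.} {\bf 7} (2005).

\bibitem{albrittonbarker} D. Albritton and T. Barker, On local Type I singularities of the Navier-Stokes equations and Liouville theorems, {\it J. Math. Fluid Mech.} {\bf 21} (2019).

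\bibitem{ab} L. Alp\"oge and T. Buckmaster, announcement of Type I blow up for the unforced Navier-Stokes equations (2026), as reported in \cite[Section 1.4]{gevrey}.

\bibitem{barkerprange} T. Barker and C. Prange, Quantitative regularity for the Navier-Stokes equations via spatial concentration, {\it Comm. Math. Phys.} {\bf 385} (2021).

\bibitem{bp} J. Bourgain and N. Pavlovi\'c, Ill-posedness of the Navier-Stokes equations in a critical space in 3D, {\it J. Funct. Anal.} {\bf 255} (2008).

\bibitem{bk} J. Bricmont and A. Kupiainen, Universality in blow-up for nonlinear heat equations, {\it Nonlinearity} {\bf 7} (1994).

\bibitem{cg} J.-Y. Chemin and I. Gallagher, Wellposedness and stability results for the Navier-Stokes equations in $\R^3$, {\it Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} {\bf 26} (2009).

\bibitem{cheminzhang} J.-Y. Chemin and P. Zhang, On the critical one component regularity for 3-D Navier-Stokes system, {\it Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 49} (2016).

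\bibitem{cly} Z. Chen, S. Liu and Z. Yin, Uniqueness and non-uniqueness of smooth solutions to the incompressible Navier-Stokes equations in critical Besov spaces $\dot B^{-1}_{\infty,q}$, arXiv:2611.25612.

\bibitem{cp} M. P. Coiculescu and S. Palasek, Non-uniqueness of smooth solutions of the Navier-Stokes equations from critical data, arXiv preprint (2025).

\bibitem{gevrey} {\it Finite-time blowup of Navier-Stokes with Gevrey forcing}, arXiv:2612.23519.

\bibitem{fujitakato} H. Fujita and T. Kato, On the Navier-Stokes initial value problem I, {\it Arch. Rational Mech. Anal.} {\bf 16} (1964).

\bibitem{germain} P. Germain, The second iterate for the Navier-Stokes equation, {\it J. Funct. Anal.} {\bf 255} (2008).

\bibitem{giga} Y. Giga, Solutions for semilinear parabolic equations in $L^p$ and regularity of weak solutions of the Navier-Stokes system, {\it J. Differential Equations} {\bf 62} (1986).

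\bibitem{gtq1} C. Gonz\'alez-Tokman and A. Quas, A semi-invertible operator Oseledets theorem, {\it Ergodic Theory Dynam. Systems} {\bf 34} (2014).

\bibitem{gtq2} C. Gonz\'alez-Tokman and A. Quas, A concise proof of the multiplicative ergodic theorem on Banach spaces, {\it J. Mod. Dyn.} {\bf 9} (2015).

\bibitem{knss} G. Koch, N. Nadirashvili, G. Seregin and V. \v Sver\'ak, Liouville theorems for the Navier-Stokes equations and applications, {\it Acta Math.} {\bf 203} (2009).

\bibitem{kochtataru} H. Koch and D. Tataru, Well-posedness for the Navier-Stokes equations, {\it Adv. Math.} {\bf 157} (2001).

\bibitem{leiren} Z. Lei and X. Ren, A simplified proof of finite-time blowup of Navier-Stokes with smooth forcing, arXiv:2611.41379.

\bibitem{leray} J. Leray, Sur le mouvement d'un liquide visqueux emplissant l'espace, {\it Acta Math.} {\bf 63} (1934).

\bibitem{lianlu} Z. Lian and K. Lu, Lyapunov exponents and invariant manifolds for random dynamical systems in a Banach space, {\it Mem. Amer. Math. Soc.} {\bf 206} (2010).

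\bibitem{liuzhang} Y. Liu and P. Zhang, Global solutions of 3-D Navier-Stokes system with small unidirectional derivative, {\it Arch. Ration. Mech. Anal.} {\bf 235} (2020).

\bibitem{mane} R. Ma\~n\'e, Lyapounov exponents and stable manifolds for compact transformations, in {\it Geometric Dynamics}, Lecture Notes in Math. {\bf 1007}, Springer (1983).

\bibitem{merlezaag} F. Merle and H. Zaag, Stability of the blow-up profile for equations of the type $u_t=\Delta u+|u|^{p-1}u$, {\it Duke Math. J.} {\bf 86} (1997).

\bibitem{nrs} J. Ne\v cas, M. R\r u\v zi\v cka and V. \v Sver\'ak, On Leray's self-similar solutions of the Navier-Stokes equations, {\it Acta Math.} {\bf 176} (1996).

\bibitem{openai} OpenAI, Finite time blowup for Navier-Stokes, manuscript, September 2026.

\bibitem{palasek} S. Palasek, Arbitrary norm growth in the 3D Navier-Stokes equations, arXiv preprint (2025).

\bibitem{ruelle} D. Ruelle, Characteristic exponents and invariant manifolds in Hilbert space, {\it Ann. of Math.} {\bf 115} (1982).

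\bibitem{taoloc} T. Tao, Localisation and compactness properties of the Navier-Stokes global regularity problem, {\it Anal. PDE} {\bf 6} (2013).

\bibitem{taoquant} T. Tao, Quantitative bounds for critically bounded solutions to the Navier-Stokes equations, {\it Proc. Sympos. Pure Math.} {\bf 104} (2021).

\bibitem{tsai} T.-P. Tsai, On Leray's self-similar solutions of the Navier-Stokes equations satisfying local energy estimates, {\it Arch. Rational Mech. Anal.} {\bf 143} (1998).

\bibitem{yoneda} T. Yoneda, Ill-posedness of the 3D Navier-Stokes equations in a generalized Besov space near $BMO^{-1}$, {\it J. Funct. Anal.} {\bf 258} (2010).

\end{thebibliography}

\end{document}
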